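\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

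\begin{document}

\title[Rigidity without invariant measures]{Rigidity of higher rank lattice actions\\ without invariant measures or lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a weakly irreducible higher rank lattice, with or without property (T). We prove that every smooth $\Gamma$-action on an infranilmanifold with an Anosov element is smoothly conjugate to an affine action. This removes the invariant measure, irreducibility and lifting hypotheses from a theorem of Lee, and the lifting hypothesis and the restriction on simple factors from a theorem of Brown, Rodriguez Hertz and Wang. We also obtain semiconjugacy and local rigidity theorems.

The main tool is a vanishing theorem for first cohomology with coefficients in a finite dimensional representation tensored with an arbitrary isometric Banach representation.
\end{abstract}

\maketitle
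\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple real algebraic Lie group with no compact factor. A lattice $\Gamma<G$ is commensurable with a product of irreducible lattices in normal subgroups of $G$. It is \emph{weakly irreducible} if each of these normal subgroups has real rank at least two. Simple factors of rank one are allowed, so $\Gamma$ may fail to have property (T). A basic example is $\SL_2(\Z[\sqrt2])<\SL_2(\R)\times\SL_2(\R)$, which acts on $\mathbb T^4$ with Anosov elements.

We study actions of such lattices on closed connected manifolds. No action is assumed to preserve a measure or to lift to the universal cover.

\subsection{Main rigidity results}
In all statements, $\Gamma$ is a weakly irreducible lattice in $G$.

\subsubsection*{Global rigidity}
Our main result classifies Anosov actions on infranilmanifolds.

\begin{THM}[Global rigidity]\label{A}
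Let $\alpha$ be an action of $\Gamma$ by homeomorphisms on a compact infranilmanifold $M$.
\begin{enumerate}
\item Suppose that some $\alpha(\gamma_0)$ is topologically conjugate to a hyperbolic affine map of $M$. This holds if $\alpha(\gamma_0)$ is a $C^1$ Anosov diffeomorphism. Then $\alpha$ is topologically conjugate to an affine action on an infranilmanifold.
\item If $\alpha$ is a $C^\infty$ action and some $\alpha(\gamma_0)$ is Anosov, then the conjugacy is a $C^\infty$ diffeomorphism.
\end{enumerate}
If $M$ is a nilmanifold, the affine action can be taken on $M$, with a finite index subgroup acting by automorphisms.
\end{THM}

By Margulis superrigidity, a finite dimensional real representation $\tau$ of $\Gamma$ agrees on a finite index subgroup with a representation of the product of a finite cover of $G$ and a compact group. We say that $\tau$ has \emph{rank at least $r$} if, on each irreducible summand, the real ranks of the simple factors that act nontrivially add up to at least $r$. Rank at least one means that no nonzero vector has a bounded orbit. If $G$ has no factor of rank one, this is the same as rank at least two.

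An action on a nilmanifold $N/\Lambda$ gives a homomorphism $\Gamma\to\Out(\Lambda)$. Hence it gives a representation on the sum of the successive quotients of the upper central series of $\operatorname{Lie}(N)$. We call this representation the \emph{linear data}. It is defined whether or not the action lifts.

\begin{THM}[Semiconjugacy]\label{B}
Let $\alpha$ be an action of $\Gamma$ by homeomorphisms on a compact nilmanifold $M=N/\Lambda$, with linear data of rank at least two. Then there are a finite index subgroup $\Gamma'$, an action $\rho$ of $\Gamma'$ on $M$ by automorphisms, and a continuous surjection $h\colon M\to M$ homotopic to the identity, such that $h\circ\alpha(\gamma)=\rho(\gamma)\circ h$ for all $\gamma\in\Gamma'$. Moreover, $\alpha|_{\Gamma'}$ lifts to $N$.
\end{THM}

\subsubsection*{Local rigidity}
Actions are compared on a fixed finite generating set. Let $\Lambda$ be a cocompact lattice in a connected Lie group $H$. The derivative of an affine action on $H/\Lambda$ in a right invariant frame is a representation on $\operatorname{Lie}(H)$, which we call its \emph{linear part}.

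\begin{THM}[Local rigidity]\label{C}
Let $\cA_0$ be an affine action of $\Gamma$ on $H/\Lambda$ whose linear part has rank at least two. For every continuous action $\alpha$ sufficiently $C^0$ close to $\cA_0$, there is a continuous map $h$ close to the identity with $h\circ\alpha(\gamma)=\cA_0(\gamma)\circ h$ for all $\gamma\in\Gamma$. If $\alpha$ is a $C^1$ action sufficiently $C^1$ close to $\cA_0$, then $h$ is a homeomorphism.
\end{THM}

The next statement has no condition on the rank of the linear part.

\begin{COR}\label{D}
Let $\cA_0$ be an affine action of $\Gamma$ on a compact nilmanifold, with an Anosov element. Every $C^1$ action $\alpha$ sufficiently $C^1$ close to $\cA_0$ is conjugate to $\cA_0$ by a homeomorphism close to the identity. If $\alpha$ is $C^\infty$, this homeomorphism is a $C^\infty$ diffeomorphism.
\end{COR}

\begin{rmk}
The closest earlier results are those of \cite{Lee} and \cite{BRHW}.
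\begin{enumerate}
\item Lee \cite{Lee} proved global rigidity on nilmanifolds for the same lattices under three more hypotheses: the action lifts, it preserves a fully supported probability measure, and the induced $G$-action is weakly irreducible for that measure. Lee expected that the assumptions on the measure could be dropped. Theorem \ref{A} drops all three, and Corollary \ref{D} removes the measure hypotheses from Lee's local theorem for Anosov actions on nilmanifolds.
\item Brown, Rodriguez Hertz and Wang \cite{BRHW} proved Theorem \ref{A} on nilmanifolds when every simple factor has rank at least two and the action lifts. They verified lifting in several cases, including cocompact lattices and measure preserving actions. They proved Theorem \ref{B} under the same two assumptions, when the linear data contains a hyperbolic element. So Theorems \ref{A} and \ref{B} go beyond \cite{BRHW} also for nonuniform lattices with property (T).
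\item We do not treat local rigidity of non-Anosov actions whose linear part has a summand of rank one, such as translation actions of $\SL_2(\Z[\sqrt2])$. Nor do we claim smoothness in Theorem \ref{C}. In these respects the conditional local theorem of \cite{Lee} is not superseded.
\end{enumerate}
\end{rmk}

When all simple factors have higher rank, local rigidity under $C^1$ or smoother perturbations is due to Katok and Spatzier \cite{KS} for Anosov actions, to Margulis and Qian \cite{MQ} for weakly hyperbolic ones, and to Fisher and Margulis \cite{FM} in general. For these groups, the point of Theorem \ref{C} is that it allows arbitrary $C^0$ perturbations. Margulis and Qian also proved topological global rigidity in the presence of an invariant measure. See \cite{Sp} for a recent survey.

Very recently, Lee and Maldonado \cite{LM} classified volume preserving Anosov actions of lattices in higher rank simple groups on arbitrary closed manifolds. They ask whether an Anosov action must preserve a volume. Theorem \ref{A} answers this affirmatively for our lattices on infranilmanifolds.

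\subsection{A vanishing theorem}
We replace cocycle superrigidity by the following statement.

\begin{THM}[Simple version of Theorem \ref{van}]\label{E}
Let $V$ be a representation of $\Gamma$ of rank at least two, and let $B$ be any Banach space with a linear isometric $\Gamma$-action. Then
\[H^0(\Gamma,V\otimes B)=H^1(\Gamma,V\otimes B)=0.\]
\end{THM}

For Hilbert spaces, results of this type are due to Fisher and Hitchman \cite{FH}. We need the spaces $C(M)$ and $C(M)/\R$. The second one absorbs the obstruction to lifting.

For summands of rank one, the only obstruction to vanishing comes from vectors of $B$ that are continuous for the topology of a rank one factor, as in Shalom's work \cite{Sh}. The main dynamical step of the paper shows that one Anosov element rules out nonconstant functions of this kind.

\subsection{Outline of the paper}
Section \ref{s:pre} fixes notation and lists the results we quote. Section \ref{s:van} proves the vanishing theorem. The use there of a hyperbolic element of a split torus and of kernels of roots follows the idea of \cite{BRHW}. Section \ref{s:loc} proves Theorem \ref{C}, and Section \ref{s:glob} proves Theorems \ref{A} and \ref{B}. From \cite{BRHW} we also take the semigroups generated by elements $\gamma_0^n\eta\gamma_0^n$, and the plan of deducing smoothness from \cite{PR03} and \cite{RHW}. Section \ref{s:app} contains Corollary \ref{D}.

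\section{Preliminaries}\label{s:pre}

\subsection{Algebraic groups}
From now on the lattice of the introduction is called $\Gamma_0$, and $G,\Gamma$ denote an arithmetic model for it.

By the arithmeticity theorem \cite{Mar}, there is a simply connected semisimple $\Q$-group $\bG=\prod_i\bG_i$, with each $\bG_i$ almost $\Q$-simple and of real rank at least two, such that a torsion free finite index subgroup $\Gamma<\bG(\Z)$ is identified with a finite index subgroup of $\Gamma_0$. To \emph{shrink} $\Gamma$ is to replace it by a finite index subgroup.

The group $G=\bG(\R)$ is connected and is a direct product of almost simple factors, some of which may now be compact. The lattice $\Gamma$ is finitely presented and Zariski dense. For a noncompact simple factor $F$ of $G$, let $L(F)$ be
\begin{itemize}
\item the product of all noncompact factors, if $F$ has rank at least two;
\item the product of the noncompact factors other than $F$, if $F$ has rank one.
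\end{itemize}
In both cases $L(F)\cap\bG_i(\R)$ is noncompact for every $i$. We use three standard facts.

\begin{enumerate}
\item[(F1)] Let $k=\Q$ or $\R$. A homomorphism from a finite index subgroup of $\Gamma$ to the $k$-points of a linear algebraic $k$-group agrees, on a smaller finite index subgroup, with a $k$-morphism of $\bG$. This is superrigidity \cite[Ch.~VIII, Theorem B]{Mar}, applied to each $\bG_i$.
\item[(F2)] $\Gamma$ has dense image in $G/L(F)$, by strong approximation \cite[Ch.~7]{PlR}.
\item[(F3)] Let $d$ be a right invariant Riemannian metric on $G$. The word length in $\Gamma$ satisfies $|\gamma|\le C(1+d(e,\gamma))$ \cite{LMR}. Let $\Omega$ be a Borel fundamental domain for $G/\Gamma$ with $d(e,\omega)\le d(e,\omega\gamma)$ for all $\omega\in\Omega$ and $\gamma\in\Gamma$. Then $\int_\Omega e^{\epsilon d(e,\omega)}\,d\omega<\infty$ for some $\epsilon>0$ \cite{KM}.
\end{enumerate}

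We also need the generic elements of Prasad and Rapinchuk. The form below is the one used in \cite[\S8]{BRHW} and \cite[\S6]{Lee}.

\begin{theorem}[\cite{PR03,PR05}]\label{PR}
Every Zariski dense subsemigroup of $\Gamma$ contains a regular semisimple element $\delta$ with the following properties. The maximal $\Q$-torus $\bT=Z_{\bG}(\delta)^\circ$ contains $\delta$ and a maximal $\R$-split torus of $\bG$. The image of $\operatorname{Gal}(\overline\Q/\Q)$ in $\Aut X^*(\bT)$ contains the Weyl group.
\end{theorem}

Call such a $\delta$ \emph{generic}, and put $\bT_i=\bT\cap\bG_i$ and $\Sigma=\Gamma\cap\bT(\R)$.

\begin{lem}\label{torus}
Every $\Q$-subtorus of $\bT$ is a product of some of the $\bT_i$, and $\bT$ has no nontrivial $\Q$-character. The group $\Sigma$ is a cocompact lattice in $\bT(\R)$ and is Zariski dense in $\bT$.
\end{lem}

\begin{proof}
The space $X^*(\bT)\otimes\Q$ is a sum of pairwise nonisomorphic nontrivial irreducible modules for the Weyl group, one for each absolutely simple factor. The Galois group permutes transitively those that belong to a given $\bG_i$. This gives the first sentence, and Dirichlet's unit theorem then gives cocompactness. Every $\bT_i(\R)$ is noncompact, so no finite index subgroup of $\Sigma$ lies in a proper $\Q$-subtorus.
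\end{proof}

\subsection{Nilmanifolds}
Let $M=N/\Lambda$ carry the metric induced by a right invariant metric on $N$. Let $Z$ be the center of $N$, and let $\fn$ and $\fz$ be the Lie algebras of $N$ and $Z$. Write $\ell_b$ for left translation by $b$. We use one symbol for an automorphism of $\Lambda$ and for the maps it induces on $N$, $\fn$ and $M$. An affine map $\ell_b\theta$ is \emph{hyperbolic} if $\theta$ has no eigenvalue of modulus one on $\fn$. By Franks and Manning \cite{Fr,Man}, an Anosov diffeomorphism of an infranilmanifold is topologically conjugate to a hyperbolic affine map homotopic to it.

\begin{lem}[cf.\ \cite{Wal}]\label{aff}
\begin{enumerate}
\item[(a)] An affine map homotopic to a hyperbolic automorphism $\theta$ is conjugate to $\theta$ by a translation.
\item[(b)] A homeomorphism of $M$ that conjugates a hyperbolic affine map to an affine map is affine.
\end{enumerate}
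\end{lem}

\begin{proof}
(a) The map has the form $\ell_b\theta$. By induction along the central series, $b=n\theta(n)^{-1}$ for some $n\in N$. Then $\ell_b\theta=\ell_n\theta\ell_n^{-1}$.

(b) Every homeomorphism is homotopic to an automorphism. Composing with affine maps and using (a), we may assume that our homeomorphism is homotopic to the identity and commutes with a hyperbolic automorphism $\theta$. It has a lift $x\mapsto\exp(u(x))x$ with $u\in C(M,\fn)$. Conjugation by $\theta$ changes this lift by a central element of $\Lambda$. So the class of $u$ in $C(M,\fn)/\fz$ is fixed by the hyperbolic operator $u\mapsto\theta\circ u\circ\theta^{-1}$. Hence $u$ is a constant in $\fz$.
\end{proof}

We quote two more results. The flow $\exp(tX)$ is minimal on $M$ if the image of $X$ in $\fn/[\fn,\fn]$ lies in no proper rational subspace \cite{AGH}. The second is the following.

\begin{theorem}[\cite{RHW}]\label{RHW}
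Let a $C^\infty$ action of $\Z^r$, $r\geq2$, on a nilmanifold have an Anosov element. Suppose that its affine linearization has no rank one factor, that is, no nontrivial algebraic quotient on which a finite index subgroup acts through a cyclic group. Then the action is $C^\infty$ conjugate to its linearization.
\end{theorem}

\subsection{Cones and semigroups}
Let $g$ be a hyperbolic automorphism of a vector bundle over a compact space, possibly a point, with splitting $E^u\oplus E^s$. Consider the cones $C^u=\{\|v^s\|\le\|v^u\|\}$ and $C^s=\{\|v^u\|\le\|v^s\|\}$. Call a bundle automorphism \emph{adapted} if it maps $C^u\setminus0$ into the interior of $C^u$ and at least doubles norms there, and its inverse does the same for $C^s$.

Adapted automorphisms form a semigroup, and they are hyperbolic by the cone criterion. If $\eta E^u\cap E^s=0$ in every fiber, then $g^n\eta g^n$ is adapted for all large $n$. Indeed, $g^nC^u$ is a thin cone around $E^u$, its image under $\eta$ is uniformly transverse to $E^s$, and $g^n$ returns that image to $C^u$ with large expansion. The inverse is treated in the same way.

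\begin{lem}[cf.\ \cite{BRHW}]\label{dense}
Let $\gamma_0\in\Gamma$ and let $U\subset\bG$ be nonempty and Zariski open. For any choice of integers $n(\eta)$, the set $\{\gamma_0^n\eta\gamma_0^n:\eta\in U\cap\Gamma,\ n\ge n(\eta)\}$ is Zariski dense in $\bG$.
\end{lem}

\begin{proof}
The Zariski closure $Y$ of $\{\gamma_0^n:n\ge n(\eta)\}$ satisfies $\gamma_0Y\subset Y$. Hence $\gamma_0Y=Y$, and so $e\in Y$. The closure of our set therefore contains $U\cap\Gamma$, which is dense.
\end{proof}

\section{Vanishing of first cohomology}\label{s:van}

Let $B$ be a Banach space with a linear isometric $\Gamma$-action, and let $F$ be a rank one factor of $G$. A vector $v\in B$ is \emph{$F$-continuous} if $\gamma_nv\to v$ for every sequence $\gamma_n\in\Gamma$ that tends to the identity in $G/L(F)$.

\begin{theorem}\label{van}
Let $\tau$ be an irreducible real representation of $G$ on $V$, on which some noncompact factor acts nontrivially. If there is only one such factor $F$ and it has rank one, assume that every $F$-continuous vector of $B$ is $\Gamma$-invariant. Then $H^0(\Gamma,V\otimes B)=H^1(\Gamma,V\otimes B)=0$.
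\end{theorem}

Restriction to a finite index subgroup is injective on cohomology with coefficients in a real vector space. So Theorem \ref{E} follows from Theorem \ref{van} and (F1). Taking $B=\R$, we also get
\begin{equation}\label{fd}
H^1(\Gamma_0,V)=H^1(\Gamma,V)=0\quad\text{if $V$ has rank at least one.}
\end{equation}

\subsection{Induction}
Since $\Gamma$ is countable, we may assume that $B$ is separable. Give $\Omega$ measure one. For $0<p\le1$, let $\cB$ be the space of classes of measurable maps $\psi\colon G\to B$ such that
\[\psi(x\gamma)=\gamma^{-1}\psi(x),\qquad |\psi|:=\int_\Omega\|\psi\|^p<\infty .\]
This is a complete $p$-normed space. The formula $(\pi(g)\psi)(x)=\psi(g^{-1}x)$ defines a continuous isometric representation of $G$. We allow small $p$ in order to handle the cusps.

Let $c\colon\Gamma\to V\otimes B$ be a cocycle, and let $\gamma*w=\gamma w+c(\gamma)$ be the associated affine action. Consider measurable maps $f\colon G\to V\otimes B$ with $f(x\gamma)=\gamma^{-1}*f(x)$. The group $G$ acts on them by left translation. If $\phi$ is a difference of two such maps, then $\hat\phi(x)=(\tau(x)\otimes1)\phi(x)$ satisfies $\hat\phi(x\gamma)=(1\otimes\gamma^{-1})\hat\phi(x)$. Left translation of $\phi$ corresponds to the action of $\tau\otimes\pi$ on $\hat\phi$.

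Let $f_0$ be the equivariant map that vanishes on $\Omega$, and put $b(g)=(gf_0-f_0)^{\wedge}$. For $\omega\in\Omega$, write $g^{-1}\omega=\omega'\kappa$ with $\omega'\in\Omega$ and $\kappa\in\Gamma$. Then
\[b(g)(\omega)=(\tau(\omega)\otimes1)\,c(\kappa^{-1}),\]
and the choice of $\Omega$ gives
\[d(e,\kappa)\le2d(e,g^{-1}\omega)\le2d(e,\omega)+2d(e,g^{-1}).\]
Now $\|c(\gamma)\|\le Ce^{C|\gamma|}$ and $\|\tau(x)\|\le Ce^{Cd(e,x)}$. By (F3), there is $C'$ such that $e^{-C'd(e,\omega)}\|b(g)(\omega)\|$ is bounded for $\omega\in\Omega$ and $g$ in any compact set.

Fix $p$ so small that $e^{pC'd(e,\cdot)}$ and $\|\tau(\cdot)\|^p$ are integrable on $\Omega$. Then $b\colon G\to V\otimes\cB$ is a cocycle. It is continuous by dominated convergence, because the measure of $\Omega\setminus g\Omega$ tends to $0$ as $g\to e$.

If $b(g)=g\hat\phi-\hat\phi$ for all $g$, then $f_0-\phi$ is $G$-invariant. It is then essentially constant, and its value is a fixed point of the affine $\Gamma$-action. Similarly, a $\Gamma$-invariant vector $v\in V\otimes B$ gives the $G$-invariant element $x\mapsto(\tau(x)\otimes1)v$ of $V\otimes\cB$. So it suffices to show that $(V\otimes\cB)^G=0$ and that $b$ is a coboundary.

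\begin{lem}\label{cont}
Let $L=L(F)$.
\begin{enumerate}
\item[(a)] On $\cB^L$, the function $|\cdot|^{1/p}$ is a norm.
\item[(b)] If $F$ has rank one and every $F$-continuous vector is invariant, then $G$ acts trivially on $\cB^L$.
\end{enumerate}
\end{lem}

\begin{proof}
An element $\psi\in\cB^L$ is a function on $G/L$, and $\|\psi(\cdot)\|$ is $\Gamma$-invariant. By (F2) it is essentially constant. So $|\psi|^{1/p}$ is the essential supremum norm, which proves (a).

It follows that $\pi(g)\psi\to\psi$ uniformly as $g\to e$. By convolution, $\psi$ has a continuous representative. The identity $\gamma^{-1}\psi(e)=\psi(\gamma)$ shows that $\psi(e)$ is $F$-continuous. In case (b) it is therefore invariant, and $\psi$ is constant by (F2).
\end{proof}

\subsection{Proof of Theorem \ref{van}}
Let $A$ be the identity component of the real points of a maximal $\R$-split torus. Write $V=\bigoplus V_\chi$ for the weight decomposition, in which $a\in A$ acts on $V_\chi$ by $e^{\chi(a)}$.

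Let $\cC$ be any complete $p$-normed space with a continuous isometric $G$-action. By Mautner's lemma, a vector of $\cC$ fixed by a nontrivial element of $A\cap F$ is fixed by the simple factor $F$. Comparing norms on each $V_\chi\otimes\cC$ gives
\begin{equation}\label{split}
(V\otimes\cC)^S=V^S\otimes\cC^S\qquad\text{for every subgroup }S\subset A.
\end{equation}
Suppose that a noncompact factor $F$ acts nontrivially on $V$. Then $V^F=0$ by irreducibility. By \eqref{split} and Mautner's lemma, $(V\otimes\cC)^F\subset V\otimes\cC^F$, so
\begin{equation}\label{noinv}
(V\otimes\cC)^F=V^F\otimes\cC^F=0 .
\end{equation}
This proves the statement about $H^0$. It also shows that \emph{a cocycle $G\to V\otimes\cC$ that vanishes on $F$ is zero}, since its values on the other factors are $F$-invariant.

Fix such an $F$, and put $L=L(F)$ and $\cC=\cB/\cB^L$. We denote the representation on $\cC$ by $\pi$ as well. For a restricted root $\beta$ of $F$, let $S_\beta\subset A$ be its kernel. Then $S_\beta\subset L$, and $S_\beta$ meets every simple factor of $L$ nontrivially. Hence $\cB^{S_\beta}=\cB^L$.

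Suppose $a\in S_\beta$ and $\pi(a)\psi-\psi\in\cB^L$. Then $\pi(a^n)\psi-\psi=n(\pi(a)\psi-\psi)$ is bounded in $n$, so $\pi(a)\psi=\psi$. Consequently
\begin{equation}\label{kerb}
\cC^{S_\beta}=0 .
\end{equation}
Let $\bar b$ be the image of $b$ in $V\otimes\cC$. The first three steps show that $\bar b$ is a coboundary.

\medskip\noindent\textbf{Step 1. Nonzero weights.}
Choose $a_0\in A$ on which no nonzero weight vanishes. For $\chi\ne0$, the operator $a_0-1$ is invertible on $V_\chi\otimes\cC$, by a geometric series. After subtracting a coboundary, we have $\bar b(a_0)\in V_0\otimes\cC$. Since $(a_0-1)\bar b(a)=(a-1)\bar b(a_0)$, it follows that $\bar b(A)\subset V_0\otimes\cC$.

\medskip\noindent\textbf{Step 2. The zero weight.}
Let $X$ be a root vector of $F$ for the root $\beta$, and let $u_t=\exp(tX)$. We also write $X$ for $d\tau(X)\otimes1$, and $\pi$ for $1\otimes\pi$. For $a\in A$ and $t'=e^{\beta(a)}t$, the relation $au_t=u_{t'}a$ gives
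\[\bar b(u_{t'})=a\,\bar b(u_t)+(1-u_{t'})\bar b(a).\]
Take components in $V_\beta\otimes\cC$. Since $\bar b(a)$ has weight zero,
\[\bar b_\beta(u_{t'})=e^{\beta(a)}\pi(a)\bar b_\beta(u_t)-t'\pi(u_{t'})X\bar b(a).\]
For $t\ne0$ put $w_t=t^{-1}\pi(u_t)^{-1}\bar b_\beta(u_t)$. The last identity becomes
\begin{equation}\label{wt}
w_{t'}=\pi(a)w_t-X\bar b(a).
\end{equation}
If $a\in S_\beta$, then $t'=t$, so $(\pi(a)-1)w_t=X\bar b(a)$ does not depend on $t$. By \eqref{kerb}, $w_t=w_1$ for all $t\neq0$. Now \eqref{wt} gives
\[X\bar b(a)=(\pi(a)-1)w_1\qquad\text{for \emph{all} }a\in A.\]

Let $X_1,\dots,X_q$ be root vectors that span all the root spaces of $F$, and let $w^{(1)},\dots,w^{(q)}$ be the corresponding vectors $w_1$. The $X_j$ have no common kernel in $V$, because $V^F=0$. So there are linear maps $R_j\colon V\to V_0$ such that $\sum R_jX_j$ is the identity on $V_0$. The vector $w=\sum(R_j\otimes1)w^{(j)}\in V_0\otimes\cC$ satisfies $\bar b(a)=aw-w$. After subtracting its coboundary, $\bar b$ vanishes on $A$.

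\medskip\noindent\textbf{Step 3. Root subgroups.}
With $X$ as above, $u=\exp X$ commutes with $S_\beta$. So $\bar b(u)$ is $S_\beta$-invariant, and it vanishes by \eqref{split} and \eqref{kerb}. These elements generate $F$. Thus $\bar b$ vanishes on $F$, and hence on $G$.

\medskip\noindent\textbf{Step 4. Conclusion.}
After subtracting a coboundary, $b$ takes values in $V\otimes\cB^L$. There is a noncompact factor $F'$ that acts nontrivially on $V$ and trivially on $\cB^L$. Indeed, if some factor of $L$ acts nontrivially on $V$, take that factor. Otherwise we are in the exceptional case of the theorem, and Lemma \ref{cont}(b) lets us take $F'=F$.

Since $V^{F'}=0$, there are $g_j\in F'$ and $R'_j\in\operatorname{End}V$ with $\sum R'_j(\tau(g_j)-1)=\id$. Put $v=\sum(R'_j\otimes1)b(g_j)$. Let $\xi$ be a continuous functional on $\cB^L$. By Whitehead's lemma, the continuous cocycle $(1\otimes\xi)b\colon F'\to V$ is the coboundary of some vector, and that vector must be $(1\otimes\xi)v$. Functionals separate points by Lemma \ref{cont}(a). So $b(g)=gv-v$ on $F'$, and hence on $G$ by the remark after \eqref{noinv}. \qed

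\section{Local rigidity}\label{s:loc}

We prove Theorem \ref{C} by Newton's method; compare \cite{Fi}. Let $\tau$ be the linear part of $\cA_0$, acting on $\fh=\operatorname{Lie}(H)$. Fix a finite presentation of $\Gamma_0$ with symmetric generating set $S$ and relators $R$. For $W=\fh\otimes B$, define $d^0\colon W\to W^S$ and $d^1\colon W^S\to W^R$ by
\[(d^0v)_s=sv-v,\qquad(d^1b)_{s_1\cdots s_m}=\sum_js_1\cdots s_{j-1}b_{s_j}.\]
The next lemma is a familiar limiting argument; compare \cite{BS}.

\begin{lem}\label{unif}
There is $C$, independent of the isometric representation $B$, such that $\|v\|\le C\|d^0v\|$ and $\dist(b,d^0W)\le C\|d^1b\|$.
\end{lem}

\begin{proof}
Suppose that the second inequality fails. Then there are $B_n$ and $b_n$ with $\dist(b_n,d^0W_n)=1$, $\|b_n\|\le2$ and $\|d^1b_n\|\to0$. The sequence $(b_n)$ defines a cocycle for the Banach space $\ell^\infty((B_n))/c_0((B_n))$. By Theorem \ref{E} it is a coboundary. So $\|b_n-d^0v_n\|\to0$ for some $v_n$, a contradiction. The first inequality follows in the same way from $H^0=0$.
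\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $M=H/\Lambda$, and let $B=C(M)$ with the action induced by $\alpha$. Then $W=C(M,\fh)$. The group $\Gamma_0$ acts on $C(M,M)$ by $\gamma\cdot h=\cA_0(\gamma)\circ h\circ\alpha(\gamma)^{-1}$. Write $e^vh$ for the map $x\mapsto\exp(v(x))h(x)$. Then $\gamma\cdot(e^vh)=e^{\gamma v}(\gamma\cdot h)$.

Let $\Delta(h)=\max_{s\in S}d_{C^0}(s\cdot h,h)$. If $\Delta(h)$ is small, then $s\cdot h=e^{b_s}h$ with $\|b_s\|=O(\Delta(h))$. Here and below, the implied constants do not depend on $\alpha$ or $h$. For a relator $s_1\cdots s_m$ we get
\[h=e^{s_1\cdots s_{m-1}b_{s_m}}\cdots e^{s_1b_{s_2}}e^{b_{s_1}}h .\]
Small nontrivial elements of $H$ have no fixed point in $M$. So this product of exponentials is trivial, and $\|d^1b\|=O(\Delta(h)^2)$.

By Lemma \ref{unif}, there is $v$ with $\|v\|=O(\Delta(h))$ and $\|b+d^0v\|=O(\Delta(h)^2)$. The map $h'=e^vh$ satisfies $s\cdot h'=e^{sv}e^{b_s}e^{-v}h'$, so $\Delta(h')=O(\Delta(h)^2)$. Start from $h=\id$ and iterate. The maps converge uniformly to a fixed point $h$ with $d_{C^0}(h,\id)=O(\Delta(\id))$. This is the semiconjugacy. It is onto because it is homotopic to the identity.

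No nonzero vector of $\fh$ has a bounded orbit. By compactness of the unit sphere, there is a finite set $S'\subset\Gamma_0$ with $\max_{\gamma\in S'}\|\tau(\gamma)X\|\ge4\|X\|$ for all $X$. So there is $r>0$ such that, for every $\alpha$ sufficiently $C^1$ close to $\cA_0$,
\[\max_{\gamma\in S'}d(\alpha(\gamma)x,\alpha(\gamma)y)\ge2d(x,y)\qquad\text{whenever }d(x,y)\le r.\]
Suppose $h(x)=h(y)$. Then $D=\sup_\gamma d(\alpha(\gamma)x,\alpha(\gamma)y)$ is at most $2d_{C^0}(h,\id)$, which we may assume is at most $r$. Hence $2D\le D$, and $x=y$.
\end{proof}

\section{Global rigidity}\label{s:glob}

\subsection{Setting}
Let $\alpha$ be a continuous action of $\Gamma$ on $M=N/\Lambda$.

\begin{lem}\label{model}
After shrinking $\Gamma$, there is a $\Q$-morphism $\rho\colon\bG\to\Aut(N)$ such that $\rho(\Gamma)$ preserves $\Lambda$ and every $\alpha(\gamma)$ has a lift $f_\gamma\colon N\to N$ with
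\[f_\gamma(x\lambda)=f_\gamma(x)\,\rho(\gamma)(\lambda)\qquad(\lambda\in\Lambda).\]
The lift $f_\gamma$ is unique up to $\Lambda\cap Z$.
\end{lem}

\begin{proof}
Let $\alpha_\#\colon\Gamma\to\Out(\Lambda)$ be the induced homomorphism. Apply (F1) to its composition with the map to the $\Q$-group $\Aut(N)/\Inn(N)$. Since $\Inn(N)$ is unipotent, the Levi decomposition lifts the resulting morphism to a $\Q$-morphism $\rho$ into $\Aut(N)$. The group $\Aut(\Lambda)$ is arithmetic in $\Aut(N)$, so after shrinking we have $\rho(\Gamma)\subset\Aut(\Lambda)$.

As homomorphisms to $\Out(\Lambda)$, the maps $\rho$ and $\alpha_\#$ agree modulo $(\Aut(\Lambda)\cap\Inn(N))/\Inn(\Lambda)$. This group is finite, since $\Inn(\Lambda)$ is cocompact in $\Inn(N)$. So they agree on a finite index subgroup, and there the lifts exist. Two such lifts differ by an element of $\Lambda$ that centralizes $\Lambda$.
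\end{proof}

We do not claim that $\gamma\mapsto f_\gamma$ is a homomorphism. Its failure to be one is central, and we now divide this out.

Consider continuous maps $h\colon N\to N$ with $h(x\lambda)=h(x)\lambda$, taken modulo multiplication by constants in $Z$. The formula
\[\gamma\cdot h=\rho(\gamma)\circ h\circ f_\gamma^{-1}\]
defines an action of $\Gamma$ on the set of these classes. The class of $h$ is fixed by $\gamma$ exactly when, on $M$,
\begin{equation}\label{semi}
h\circ\alpha(\gamma)=\ell_{z(\gamma)}\rho(\gamma)\circ h\qquad\text{for some }z(\gamma)\in Z,
\end{equation}
with the same identity holding for the lifts $h$ and $f_\gamma$. Each $h$ is homotopic to the identity on $M$, and hence is onto.

Writing $h(x)=\exp(u(x))x$ identifies the set of classes with the Banach space $\cW=C(M,\fn)/\fz$. Choose a $G$-invariant decomposition $\fn=V_1\oplus\dots\oplus V_m$ in which $V_1\oplus\dots\oplus V_k$ is the $k$-th term of the upper central series. Then $\cW=\bigoplus W_k$, where
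\[W_k=V_k\otimes B_k,\qquad B_1=C(M)/\R,\qquad B_k=C(M)\quad(k\ge2).\]
The group $\Gamma$ acts isometrically on $B_k$ through $\alpha$. It acts linearly on $\cW$ by $\gamma u=\rho(\gamma)\circ u\circ\alpha(\gamma)^{-1}$.

Define $c_\gamma$ by $\rho(\gamma)(f_\gamma^{-1}x)=\exp(c_\gamma(x))x$. In the coordinate $u$, the action on classes is $P_\gamma(u)=\log(\exp(\gamma u)\exp(c_\gamma))$. By the Baker--Campbell--Hausdorff formula it is triangular:
\begin{equation}\label{tri}
P_\gamma(u)_k=\gamma u_k+q_{\gamma,k}(u_{k+1},\dots,u_m),
\end{equation}
where $q_{\gamma,k}$ is bounded on bounded sets.

\begin{lem}\label{fix}
\begin{enumerate}
\item[(a)] If $\rho(\gamma)$ is hyperbolic, then $P_\gamma$ has a unique fixed point.
\item[(b)] If $H^1(\Gamma,W_k)=0$ for all $k$, then the action $P$ has a fixed point.
\item[(c)] Suppose that $\rho$ has rank at least one and $P$ fixes the class of $h$. After shrinking $\Gamma$ and composing $h$ with a central translation, $h\circ\alpha(\gamma)=\rho(\gamma)\circ h$ on $M$ for all $\gamma\in\Gamma$, and $\alpha$ lifts to $N$.
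\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from \eqref{tri} by descending induction on $k$. In (a), the operator $\gamma-1$ is invertible on $W_k$. In (b), once a fixed point $(u_{k+1},\dots,u_m)$ has been found, \eqref{tri} defines an affine action of $\Gamma$ on $W_k$.

(c) Since $h$ is onto, the map $z$ of \eqref{semi} is a cocycle with values in the torus $\mathbb T=Z/(Z\cap\Lambda)$. These cocycles form a compact abelian Lie group with Lie algebra $Z^1(\Gamma,\fz)$. By \eqref{fd}, the coboundaries have finite index in it. So some multiple $jz$, $j\geq1$, is a coboundary. Since $\mathbb T$ is divisible, after translating $h$ we may assume that $jz=0$. Then $z$ takes finitely many values, so it vanishes on a finite index subgroup. For $\gamma$ in this subgroup there is exactly one choice of $f_\gamma$ with $h\circ f_\gamma=\rho(\gamma)\circ h$ on $N$. These choices form an action.
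\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Up to finite index, the linear data is $\rho$ acting on $\bigoplus V_k$. So $H^1(\Gamma,W_k)=0$ by Theorem \ref{E}. Apply parts (b) and (c) of Lemma \ref{fix}.
\end{proof}

\subsection{$C^0$-global rigidity}
Assume that $\alpha(\gamma_0)$ is topologically conjugate to a hyperbolic affine map of $M$. Replace $\gamma_0$ by a power that lies in the subgroup given by Lemma \ref{model}. After composing the conjugacy with an automorphism, we may assume that it is homotopic to the identity. By Lemma \ref{aff}(a), we may then change coordinates so that
\[\alpha(\gamma_0)=\rho(\gamma_0)\quad\text{is a hyperbolic automorphism.}\]
In these coordinates $P_{\gamma_0}(u)=\gamma_0u$. Hyperbolicity also implies that $\rho$ has rank at least one.

To apply Theorem \ref{van}, we must show that $F$-continuous functions are constant. The element $\gamma_0$ may have a small centralizer, so we first approximate it by generic elements.

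Let $\fn=\fn^u\oplus\fn^s$ and $W_k=W_k^u\oplus W_k^s$ be the splittings for $\gamma_0$. On $W_k$ use the norm $\max(\|w^u\|,\|w^s\|)$. There is a sequence $\lambda_n\to0$ that bounds the norms of $\gamma_0^n$ on every $W_k^s$ and of $\gamma_0^{-n}$ on every $W_k^u$.

\begin{prop}\label{approx}
For every $\epsilon\in(0,1/2)$ there is a generic $\delta\in\Gamma$ such that $\rho(\delta)$ is hyperbolic and the fixed point $u$ of $P_\delta$ satisfies $\|u_k\|\le2\epsilon$ for all $k$.
\end{prop}

\begin{proof}
Let $U$ be the Zariski open neighborhood of $e$ defined by $\rho(\eta)\fn^u\cap\fn^s=0$. Fix $\eta\in U\cap\Gamma$. The block $W_k^u\to W_k^u$ of $\eta$ is an invertible matrix tensored with an isometry of $B_k$. Hence, for all $v,q\in W_k$,
\begin{equation}\label{cross}
\|v\|+\|\eta v+q\|\le C_\eta\big(\|v^s\|+\|(\eta v+q)^u\|+\|q\|\big).
\end{equation}

\emph{Claim.} For all large $n$, depending on $\eta$ and $\epsilon$, the following holds for every $k$. If $u'=P_{\gamma_0^n\eta\gamma_0^n}(u)$ and $\|u_l\|,\|u'_l\|\le1$ for all $l>k$, then
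\begin{equation}\label{step}
\max\big(\|u_k^u\|,\|(u'_k)^s\|\big)\le\epsilon\big(1+\max(\|u_k\|,\|u'_k\|)\big).
\end{equation}

To prove the claim, take $n$ with $\lambda_n\le1$. Put $v=\gamma_0^nu$ and $w=\gamma_0^{-n}u'$, so that $w=P_\eta(v)$. For every $l$ we have $\|v_l^s\|\le\|u_l\|$ and $\|w_l^u\|\le\|u'_l\|$. By \eqref{tri}, \eqref{cross} and descending induction on $l$, the components $v_l$ with $l>k$ are bounded by a constant depending only on $\eta$. One more application of \eqref{cross} gives
\[\|v_k\|+\|w_k\|\le C'_\eta\big(1+\max(\|u_k\|,\|u'_k\|)\big),\]
with $C'_\eta$ independent of $n$ and $u$. Since $u_k^u=\gamma_0^{-n}v_k^u$ and $(u_k')^s=\gamma_0^nw_k^s$, the claim holds as soon as $C'_\eta\lambda_n\le\epsilon$.

Choose $n(\eta)$ so that, for $n\ge n(\eta)$, the claim holds and $\rho(\gamma_0^n\eta\gamma_0^n)$ is adapted to the cones of $\rho(\gamma_0)$. By Lemma \ref{dense} and Theorem \ref{PR}, some product $\delta=\delta_j\cdots\delta_1$ of such elements $\gamma_0^n\eta\gamma_0^n$ is generic. The automorphism $\rho(\delta)$ is adapted, hence hyperbolic.

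Let $u^{(0)}$ be the fixed point of $P_\delta$, and put $u^{(t)}=P_{\delta_t}(u^{(t-1)})$, so that $u^{(j)}=u^{(0)}$. Let $\mu_k=\max_t\|u_k^{(t)}\|$, and suppose that $\mu_l\le1$ for all $l>k$. Every point of this cycle occurs in \eqref{step} both as $u$ and as $u'$. Therefore $\mu_k\le\epsilon(1+\mu_k)$, and so $\mu_k\le2\epsilon\le1$. Descending induction on $k$ finishes the proof.
\end{proof}

\begin{lem}\label{mix}
Let $\delta$ be generic with $\rho(\delta)$ hyperbolic, and let $F$ be a rank one factor of $G$. There is a sequence $\sigma_n\in\Sigma$, tending to the identity in $G/L(F)$, with the following property. For every $\epsilon>0$ and all large $n$, the image under $\rho(\sigma_n)$ of every $\epsilon$-ball of $M$ is $\epsilon$-dense.
\end{lem}

\begin{proof}
The torus $\bT$ contains a maximal $\R$-split torus. In the identity component of its real points, choose $a\in L(F)$ with nontrivial projection to every $\bG_i(\R)$. The group $\bT(\R)/\Sigma$ is compact, so by recurrence there are $j_n\to\infty$ and $t_n\to e$ in $\bT(\R)$ with $\sigma_n=a^{j_n}t_n\in\Sigma$. The sequence $\sigma_n$ tends to the identity in $G/L(F)$.

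Let $\fn^+$ be the sum of the eigenspaces of $\rho(a)$ with eigenvalue greater than one. Let $\fq$ be the smallest rational subspace of $\fp=\fn/[\fn,\fn]$ that contains the image of $\fn^+$. It is invariant under $\Sigma$, and hence under $\bT$. On $\fp/\fq$, the eigenvalues of $a$ lie in $(0,1]$. The determinant is a $\Q$-character of $\bT$, so it is trivial. Thus $a$ acts trivially on $\fp/\fq$.

The identity component of the kernel of $\bT$ on $\fp/\fq$ is a $\Q$-subtorus containing a power of $a$. By Lemma \ref{torus} it is all of $\bT$. Since $\delta\in\bT$ acts hyperbolically, $\fq=\fp$.

There are only countably many rational subspaces. So some $X\in\fn^+$ has image in no proper rational subspace of $\fp$, and the flow $\exp(tX)$ is minimal. Choose $R$ such that $\{\exp(tX)y:|t|\le R\}$ is $\epsilon$-dense for every $y\in M$. Since $\rho(\sigma_n)^{-1}X\to0$, for large $n$ the image of the $\epsilon$-ball around any $y$ contains $\{\exp(tX)\rho(\sigma_n)y:|t|\le R\}$.
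\end{proof}

\begin{prop}\label{nocont}
For every rank one factor $F$, the only $F$-continuous vector of $C(M)/\R$ is zero.
\end{prop}

\begin{proof}
Let $\phi\in C(M)$ represent an $F$-continuous vector, and let $\varpi$ be its modulus of continuity. Fix $\epsilon\in(0,1/2)$ and take $\delta$ from Proposition \ref{approx}. The fixed point of $P_\delta$ is represented by a surjection $h\colon M\to M$ with $d(h(x),x)\le C_0\epsilon$, where $C_0$ does not depend on $\epsilon$. The group $\Sigma$ commutes with $\delta$. By uniqueness of the fixed point, \eqref{semi} holds for all elements of $\Sigma$.

Take $\sigma_n$ from Lemma \ref{mix}. Central translations are isometries, so the affine maps $g_n=\ell_{z(\sigma_n)}\rho(\sigma_n)$ have the same density property. Fix any three points $y,y_1,y_2\in M$. For large $n$ and $i=1,2$, we can choose $x_{i,n}$ such that
\[d(h(x_{i,n}),y)\le\epsilon,\qquad d(g_nh(x_{i,n}),y_i)\le\epsilon .\]
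By \eqref{semi}, the point $x_{i,n}$ is within $(C_0+1)\epsilon$ of $y$, and $\alpha(\sigma_n)x_{i,n}$ is within $(C_0+1)\epsilon$ of $y_i$.

By $F$-continuity, the oscillation of $\phi\circ\alpha(\sigma_n)-\phi$ tends to zero. Comparing its values at $x_{1,n}$ and $x_{2,n}$ and letting $n\to\infty$, we get
\[|\phi(y_1)-\phi(y_2)|\le4\varpi\big((C_0+1)\epsilon\big).\]
Since $\epsilon$ is arbitrary, $\phi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
First let $M$ be a nilmanifold. By Proposition \ref{nocont}, the $F$-continuous vectors of every $B_k$ are invariant. Theorem \ref{van}, applied to the irreducible summands of $V_k$, gives $H^1(\Gamma,W_k)=0$. By Lemma \ref{fix}(b), the action $P$ has a fixed point. It must be the unique fixed point $u=0$ of $P_{\gamma_0}$, which is the class of the identity map. By Lemma \ref{fix}(c), after shrinking $\Gamma$ and conjugating by a translation, $\alpha|_\Gamma=\rho$.

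We may assume that $\Gamma$ is normal in $\Gamma_0$, and we again replace $\gamma_0$ by a power in $\Gamma$. For any $\gamma\in\Gamma_0$, the homeomorphism $\alpha(\gamma)$ conjugates $\rho(\gamma_0)$ to $\rho(\gamma\gamma_0\gamma^{-1})$. So it is affine by Lemma \ref{aff}(b). This argument applies to any acting group that contains $\Gamma$ with finite index.

Now let $M$ be an infranilmanifold, and let $\widehat M$ be its canonical nilmanifold cover. Every homeomorphism of $M$ lifts to $\widehat M$, and the finite deck group $D$ acts faithfully on $H_1(\widehat M;\R)$. The pairs $(\gamma,f)$, where $f$ is a lift of $\alpha(\gamma)$ to $\widehat M$, form an extension $\widehat\Gamma$ of $\Gamma_0$ by $D$. Since $\mathrm{GL}_n(\Z)$ is residually finite, the action on homology provides a finite index subgroup of $\widehat\Gamma$ that meets $D$ trivially. So, after shrinking, $\Gamma$ has finite index in $\widehat\Gamma$.

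A lift of $\alpha(\gamma_0)$ is conjugate to a hyperbolic affine map. By the nilmanifold case, a homeomorphism of $\widehat M$ makes all of $\widehat\Gamma$ affine, including $D$. This homeomorphism descends to the quotients by $D$ and gives the required conjugacy.
\end{proof}

\subsection{$C^\infty$-global rigidity}
Assume that $\alpha$ is $C^\infty$ and that $\alpha(\gamma_0)$ is Anosov, with splitting $TM=E^u\oplus E^s$. It is enough to show that the conjugacy on the nilmanifold cover is smooth. So let $M=N/\Lambda$, let $\gamma_0\in\Gamma$, and let $h$ be a homeomorphism with $h\circ\alpha(\gamma)=\rho(\gamma)\circ h$ for all $\gamma\in\Gamma$.

The next proposition is obtained in \cite{BRHW,Lee} from cocycle superrigidity. We give a short proof using only (F1). The stable projections of conjugates of $\gamma_0$ play a related role in \cite{LM}.

\begin{prop}\label{trans}
There is a nonempty Zariski open set $U\subset\bG$ such that $D\alpha(\eta)E^u\cap E^s=0$ at every point of $M$, for every $\eta\in U\cap\Gamma$.
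\end{prop}

\begin{proof}
Let $\Pi$ and $\Pi_\eta$ be the projections onto the unstable bundles, along the stable bundles, of the Anosov diffeomorphisms $\alpha(\gamma_0)$ and $\alpha(\eta\gamma_0\eta^{-1})$. The function
\[J_\eta(x)=\det\big(\Pi\,\Pi_\eta|_{E^u(x)}\big)\]
is continuous on $M$. Where it is nonzero, $\Pi$ is injective on $D\alpha(\eta)E^u$, which is the transversality we want.

Rational points of $M$ have finite $\rho(\Gamma)$-orbits. So the points with finite $\alpha(\Gamma)$-orbit are dense. Let $x$ be such a point. By (F1), the derivative representation of the stabilizer of $x$ agrees, on a finite index subgroup of $\Gamma$, with a representation $\tau_x$ of $\bG$ on $T_xM$. This subgroup contains positive powers of $\gamma_0$ and of $\eta\gamma_0\eta^{-1}$. Hence $\Pi(x)$ is the unstable spectral projection of $\tau_x(\gamma_0)$, and
\[\Pi_\eta(x)=\tau_x(\eta)\Pi(x)\tau_x(\eta)^{-1}.\]
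It follows that $J_\eta(x)=Q_{\tau_x}(\eta)$, where $Q_{\tau}$ is a regular function on $\bG$ that depends only on the isomorphism class of $\tau$ and satisfies $Q_\tau(e)=1$.

The group $\bG$ has only finitely many real representations of dimension $\dim M$, up to isomorphism. So $J_\eta$ takes finitely many values on a dense set. By continuity and connectedness, $J_\eta$ is constant. Fix one point $x$ with finite orbit, and take $U=\{Q_{\tau_x}\ne0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
For $\eta\in U\cap\Gamma$ and large $n$, the derivative of $\alpha(\gamma_0^n\eta\gamma_0^n)$ is adapted to the cones of $D\alpha(\gamma_0)$. By Lemma \ref{dense} and Theorem \ref{PR}, there is a generic $\delta$ such that $\alpha(\delta)$ is Anosov. In particular, $\rho(\delta)$ is hyperbolic. The group $\Sigma$ is free abelian of rank $r=\operatorname{rank}_\R\bG\ge2$.

As in \cite{Lee}, genericity excludes rank one factors of $\rho|_\Sigma$. Indeed, such a factor gives a subgroup $\Sigma_1<\Sigma$ of rank at least $r-1$ that acts trivially on a nonzero $\bT$-invariant quotient of $\fn$. By Lemma \ref{torus}, the identity component of the Zariski closure of $\Sigma_1$ is $\prod_{i\in I}\bT_i$ for some $I$. Since $\Sigma_1$ is discrete, this torus has real rank at least $r-1$. Each $\bT_i$ has real rank at least two, so the torus is $\bT$. Then $\delta$ acts trivially on the quotient, which contradicts hyperbolicity.

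By Theorem \ref{RHW}, a $C^\infty$ diffeomorphism $h'$ conjugates $\alpha(\delta)$ to an affine map. So $h'h^{-1}$ conjugates $\rho(\delta)$ to an affine map, and it is affine by Lemma \ref{aff}(b). Hence $h$ is a $C^\infty$ diffeomorphism.
\end{proof}

\section{Other applications}\label{s:app}

Suppose that $\Gamma_0$ acts on $N$ by automorphisms $\varphi_\gamma$, and that the action on $\fn$ has rank at least one. By \eqref{fd} and induction along the central series, every cocycle $b\colon\Gamma_0\to N$ has the form
\begin{equation}\label{nonab}
b_\gamma=n\varphi_\gamma(n)^{-1}\qquad\text{for some }n\in N.
\end{equation}

\begin{proof}[Proof of Corollary \ref{D}]
Let $\cA_0(\gamma_0)$ be Anosov, and include $\gamma_0$ among the generators. By structural stability, $\alpha(\gamma_0)$ is Anosov, and a homeomorphism $h$ close to the identity conjugates it to $\cA_0(\gamma_0)$. By Lemma \ref{aff}(b), $h$ differs from the conjugacy of Theorem \ref{A} by an affine map. So $\cA=h\alpha h^{-1}$ is affine, and $h$ is a $C^\infty$ diffeomorphism if $\alpha$ is $C^\infty$.

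For each generator $s$, the affine maps $\cA(s)$ and $\cA_0(s)$ are $C^0$ close. Hence $\cA(s)=\ell_{b_s}\cA_0(s)$ with $b_s\in N$ small, and $b_{\gamma_0}=e$. Define $\varphi_\gamma\in\Aut(N)$ by $\cA_0(\gamma)\ell_g=\ell_{\varphi_\gamma(g)}\cA_0(\gamma)$, so that its derivative is the linear part. Each of the finitely many relators evaluates on $(b_s)$ to a small element of $N$ that acts trivially on $M$, and hence to $e$. So $(b_s)$ extends to a cocycle. In \eqref{nonab}, the element $n$ is fixed by the hyperbolic automorphism $\varphi_{\gamma_0}$. Thus $n=e$ and $\cA=\cA_0$.
\end{proof}

\begin{rmk}
Suppose that in Theorem \ref{A} the manifold is a nilmanifold and the action lifts to $N$. Then the affine model lifts too, and by \eqref{nonab} the lifted model has a fixed point. Conjugating by a translation turns it into an action of the whole lattice by automorphisms. This recovers the conclusion of the global rigidity theorem of \cite{Lee}.
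\end{rmk}

Finally, affine maps preserve Haar measure, so Theorem \ref{A}(2) has the following consequence.

\begin{COR}
A $C^\infty$ action of a weakly irreducible lattice on a compact infranilmanifold with an Anosov element preserves a smooth positive density.
\end{COR}

\end{document}
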